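\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\x{\times}
\def\but{\setminus}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\RR{\mathcal{R}}
\def\m{\mathfrak{m}}
\def\lend{{\vdash}}
\def\rend{{\dashv}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\nul}{null}

\begin{document}
\title{Cochran pairing and uncomputability of the topological slice genus of links}
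\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm computes the topological slice genus, or the topological slice Euler characteristic, of $2$-component links in $S^3$.
In fact, for a certain fixed $g$ it is undecidable whether the components of such a link bound disjoint locally flat surfaces of total genus $g$ in the $4$-ball.

The construction has a parallel in Melikhov's factorization of the Conway potential function, which separates the Seifert matrix of one component from the Cochran pairing of its bands in a covering of the complement of the other.
We let the bands spell out a group with unsolvable word problem, and twist them until the Seifert matrix outweighs the Cochran pairing in a whole tower of branched coverings.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

\subsection{Slice genus}
Links are smooth, oriented and lie in $S^3$.
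A {\it surface} in $B^4$ is compact, oriented, properly and locally flatly embedded, and has no closed components.
There are two standard ways to measure the complexity of the surfaces bounded by a link $L$:
\begin{itemize}
\item the {\it slice Euler characteristic} $\chi_4(L)$ is the largest Euler characteristic of a surface in $B^4$ with boundary $L$;
\item the {\it slice genus} $g_4(L)$, defined when all linking numbers vanish, is the least total genus of disjoint surfaces in $B^4$ bounded by the individual components of $L$.
\end{itemize}

The $3$-dimensional genus can be computed using normal surfaces \cite{Ha}.
Whether its $4$-dimensional counterparts are computable is a well-known problem.
The closest earlier result that we know of is due to de Mesmay, Rieck, Sedgwick and Tancer \cite{MRST}, who showed that computing the slice Euler characteristic is NP-hard when the number of components is unbounded.

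\subsection{Uncomputability}
Disjoint sets $\A,\B\subset\N$ are called {\it recursively inseparable} if no decidable set contains $\A$ and misses $\B$.

\begin{mainthm}\label{main}
There exist an integer $g$, recursively inseparable sets $\A,\B\subset\N$, and an algorithm which for each $n\in\N$ draws a $2$-component link $L_n$ with $\lk(L_n)=0$, such that

(a) if $n\in\A$, then $g_4(L_n)=g$ and $\chi_4(L_n)=2-2g$;

(b) if $n\in\B$, then $g_4(L_n)>g$ and $\chi_4(L_n)<2-2g$.
\end{mainthm}

\begin{corollary*}
Neither $g_4$ nor $\chi_4$ is a computable function of a diagram of a $2$-component link.
\end{corollary*}

\begin{remark}
The problem remains open for knots, for $g=0$, and for smooth surfaces.
The second component is what supplies the coverings used in (b), and the surfaces in (a) come from Freedman's theory.
\end{remark}

\subsection{Cochran pairing of the bands}\label{intro-idea}
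Let $L=(K_1,K_2)$ have linking number $1$.
Using a Schur complement, Melikhov \cite[\S8]{Me} writes its Conway potential function as
\[\Omega_L(x,y)=\nabla_{K_2}(y-y^{-1})\,\det\big(M_1+(x-x^{-1})R\big),\tag{$*$}\label{melikhov}\]
and he treats linking number $0$ in a similar way.
Here $M_1=xV_1-x^{-1}V_1^T$ is made of the Seifert matrix $V_1$ of a surface for $K_1$.
The matrix $R$ consists of the Cochran pairings \cite{Co} of the cores of its bands (their equivariant linking numbers in the infinite cyclic covering of $S^3\but K_2$), with the ordinary linking numbers subtracted.

In (\ref{melikhov}) the two summands can be controlled separately: $R$ records where the bands go, and twisting the bands changes only $M_1$.
We use a similar separation, not for the infinite cyclic covering, but for finite branched coverings, mostly nonabelian.
The routes of the bands encode a computation.
A fixed amount of twisting then makes the intersection forms of infinitely many coverings positive definite at once (\S\ref{bands}).
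This restricts every other surface of the same genus, for the following reason.

Our $4$-manifolds are compact, connected, oriented and topological.
We write $\sigma$ for the signature and $\widehat\pi$ for the pro-$2$ completion of a group $\pi$.
Call a group topology {\it saturated} if for every open subgroup $V$ and every homomorphism $f\colon V\to\Z$ all the subgroups $f^{-1}(2^j\Z)$ are open.

\begin{mainthm}\label{rigidity}
Let $Y_*$ and $Y$ be $4$-manifolds with the same connected boundary $M$, such that $\chi(Y)-\sigma(Y)=\chi(Y_*)-\sigma(Y_*)$.
Suppose that
\begin{itemize}
\item $\pi_1(M)\to\pi_1(Y_*)$ is onto, and all finite coverings of $Y_*$ have positive definite intersection forms;
\item $\pi_1(M)\to\widehat{\pi_1(Y)}$ has dense image and factors through $\pi_1(Y_*)$.
\end{itemize}
Then the topology induced on $\pi_1(Y_*)$ from $\widehat{\pi_1(Y)}$ is saturated.
\end{mainthm}

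The other geometric ingredient is the tying of knots into a link along auxiliary curves.
Cochran, Friedl and Teichner \cite{CFT} showed that this preserves topological sliceness if the curves are null-homotopic in the complement of the slice disks.
Conversely, curves that survive there are detected by signatures of coverings.
This is the method of Cochran, Orr and Teichner \cite{COT}; it was combined with the Cheeger--Gromov bound in \cite{CT} and applied to the slice genus by Cha \cite{Cha1}.

\S\S\ref{words}--\ref{meridians} are purely algebraic.
\S\S\ref{bands}--\ref{whitehead} prepare the links and surfaces, Theorem \ref{rigidity} is proved in \S\ref{signatures}, and Theorem \ref{main} in \S\ref{proof}.
We write $[u,v]=uvu^{-1}v^{-1}$.

\section{Inseparable words}\label{words}

Results of the following type go back to Gurevich \cite{Gu} and Kharlampovich \cite{Kh}.
We prove the exact form that we need.

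By Minsky's simulation of partial recursive functions \cite[Ch.~14]{Min}, there is a deterministic two-counter machine with initial state $q_0$ and halting states $q_+$, $q_-$ with the following property.
Let $\A$ (respectively $\B$) be the set of $n$ such that the machine, started with counters $(n,0)$, halts in $q_+$ (respectively $q_-$).
Then $\A$ and $\B$ are recursively inseparable.
These sets are fixed from now on.

\begin{lemma}\label{algebra}
There are a finitely presented associative $\F_2$-algebra $\Lambda$, whose generators generate an ideal $\m$ with $\Lambda/\m=\F_2$, and a computable sequence of nonempty words $u_n$ in the generators, such that

(a) $u_n=0$ if $n\in\A$;

(b) $u_n\notin\m^j$ for some $j$ if $n\in\B$.
\end{lemma}

\begin{proof}
The configuration with state $q$ and counters $(i,j)$ is written as the word $\lend\alpha^iq\beta^j\rend$.
An instruction increasing the first counter is the rule $q\to\alpha q'$.
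An instruction decreasing it, with a test for zero, is the pair of rules $\alpha q\to q'$ and $\lend q\to\lend q''$.
The second counter is treated symmetrically.
For each rule $\ell\to\ell'$, a word $v\ell v'$ is a configuration if and only if $v\ell'v'$ is, and then the latter is the successor of the former.

Let $\Lambda$ be generated by all these letters and one more letter $z$.
The relations say that $z$ is central, that $q_+=0$, and that $\ell=\ell'z$ for each rule $\ell\to\ell'$.
Let $u_n=\lend\alpha^nq_0\rend$.
Then (a) is clear.

Let $n\in\B$, and suppose that the machine halts after $T$ steps in a configuration $C$.
Consider the words which contain $z$ exactly $i$ times, for some $i\le T$, and which after erasing $z$ become a configuration leading to $C$ in exactly $T-i$ steps.
They form a finite set $W$ containing $u_n$.
No word of $W$ contains $q_+$, and membership in $W$ is unaffected by moving $z$ or by exchanging $\ell$ with $\ell'z$.
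So the indicator function of $W$ defines a linear functional on $\Lambda$.
It is nonzero on $u_n$ and vanishes on $\m^j$ for large $j$.
\end{proof}

\begin{lemma}\label{group}
There are a finite presentation $Q=\langle s_1,\dots,s_l\mid r_1,\dots,r_e\rangle$, with each $s_i^2=1$ in $Q$, and a computable sequence of words $w_n$ in the $s_i$, such that

(a) $w_n=1$ in $Q$ if $n\in\A$;

(b) $w_n$ survives in a finite $2$-group quotient of $Q$ if $n\in\B$.
\end{lemma}

\begin{proof}
The Steinberg group $\St_4$ of a finitely presented ring is finitely presented \cite[Theorem 3]{KM}, and $\St_4(\F_2)=\mathrm{SL}_4(\F_2)$ is finite \cite[\S6]{St}.
Hence the kernel $Q$ of $\St_4(\Lambda)\to\St_4(\F_2)$ is finitely presented.
It is generated by the conjugates of the involutions $x_{ij}(u)$, $u\in\m$, and therefore by finitely many of them.

Let $w_n=x_{12}(u_n)$.
The relations $x_{ik}(uv)=[x_{ij}(u),x_{jk}(v)]$ express it algorithmically through the finitely many elements $x_{ij}(u)\in Q$ where $u$ is a letter, and hence through the $s_i$.
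Part (a) is clear.
For (b), the image of $Q$ in $\mathrm{GL}_4(\Lambda/\m^j)$ consists of matrices congruent to the identity modulo $\m$, so it is a finite $2$-group.
The image of $w_n$ is nontrivial as soon as $u_n\notin\m^j$.
\end{proof}

\section{A group with two meridians}\label{meridians}

We now combine Mihailova's subgroup of a product of free groups \cite{Mi} with a two-generator embedding in the style of B.~H.~Neumann and H.~Neumann \cite{NN}.

Let $S=\{a_1,\dots,a_l,b_1,\dots,b_l,c\}$.
For a word $w$ in the $s_i$ let $w(a)$ and $w(b)$ be its copies in the $a_i$ and in the $b_i$.
Let $\RR$ consist of all the words
\[[a_i,b_j],\qquad [c,\,a_ib_i],\qquad [c,\,r_j(a)],\]
and let $\omega_n=[c,\,w_n(a)]$.

Let $I=\{2^j-1\mid 0\le j\le|S|\}$ and $m=2^{|S|+2}$.
The differences of distinct elements of $I$ are pairwise distinct modulo $m$.
Thus in $\Z/m$
\[|I\cap(I+d)|\le1\quad\text{for }d\ne0.\tag{1}\label{sidon}\]
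Fix a bijection $\iota\colon S\to I\but\{0\}$.
In the free group on $x$, $y$ let $y_i=x^iyx^{-i}$.
For a word $\rho$ in $S$ let $\bar\rho$ be the result of substituting $y_{\iota(s)}y_0^{-1}$ for each $s\in S$.
We set
\[G=\big\langle x,y\ \big|\ [y_i,\bar\rho],\ i\in I,\ \rho\in\RR\big\rangle,\qquad \theta_n=[y,\bar\omega_n].\]
Let $\Gamma$ be the kernel of the abelianization map $G/\ncl{x^m,y^2}\to\Z/m\x\Z/2$.
The word $\theta_n$ represents an element of $\Gamma$.

For a map $h$ from $S$ to a group, $h^{-1}$ will denote the map $s\mapsto h(s)^{-1}$.

\begin{lemma}\label{wreath}
Let $H$ be a group and let $h\colon S\to H$ satisfy $\rho(h)=\rho(h^{-1})=1$ for all $\rho\in\RR$.
Then there is a homomorphism $\Psi_h\colon\Gamma\to H\x H$, natural in $H$, such that the first coordinate of $\Psi_h(\theta_n)$ is $\omega_n(h^{-1})\,\omega_n(h)^{-1}$.
\end{lemma}

\begin{proof}
The kernel $U$ of $G/\ncl{x^m,y^2}\to\Z/m$ has generators $y_i$, $i\in\Z/m$.
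Its relators are the $y_i^2$ and the words obtained from the $[y_i,\bar\rho]$ by shifting all indices by some $d\in\Z/m$.
Let $\tau$ be the involution interchanging the factors of $H\x H$.
We send the generators to involutions in $(H\x H)\rtimes\langle\tau\rangle$ by
\[y_{\iota(s)}\mapsto\big(h(s),h(s)^{-1}\big)\tau,\qquad y_i\mapsto\tau\ \text{ for all other }i.\]
Then $\bar\rho\mapsto\big(\rho(h),\rho(h^{-1})\big)$ for every word $\rho$, which is trivial if $\rho\in\RR$.

Now let $d\ne0$.
By (\ref{sidon}) all the letters $y_{i+d}$, $i\in I$, go to $\tau$, except at most one, which goes to an involution $\tau'$.
So all the $y_{i+d}y_d^{-1}$ go to the cyclic group $\langle\tau'\tau\rangle$.
Each $\rho\in\RR$ is a commutator, so the shift of $\bar\rho$ by $d$ goes to $1$.

Thus we get a homomorphism on $U$.
It sends $\Gamma$, which consists of the words of even length, into $H\x H$.
The value at $\theta_n$ follows from $y\mapsto\tau$.
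\end{proof}

\begin{proposition}\label{theta}
(a) If $n\in\A$, then $\theta_n=1$ in $G$.

(b) If $n\in\B$, then in every saturated topology on $\Gamma$ some open subgroup does not contain $\theta_n$.

(c) $G/\ncl{x^2,y^2}=\Z/2*\Z/2$.
\end{proposition}

The induction in (b) is similar to Agol's RFRS towers \cite{Ag}.

\begin{proof}[Proof. (a)]
In $\langle S\mid\RR\rangle$ the element $c$ commutes with $v(a)v(b)$ for every word $v$, and with each $r_j(a)$.
Hence it commutes with the conjugate of $r_j(a)$ by $v(a)v(b)$, which equals $v(a)r_j(a)v(a)^{-1}$.
Since $w_n=1$ in $Q$, it follows that $\omega_n$ is a product of conjugates of elements of $\RR^{\pm1}$.
In $G$ each $\bar\rho$, $\rho\in\RR$, is central in the subgroup generated by the $y_i$, $i\in I$.
Hence so is $\bar\omega_n$, and $\theta_n=1$.
\end{proof}

\begin{proof}[(b)]
First we note that every composition $\Gamma\xrightarrow{\psi}E\to P$, where $E$ is free and $P$ is a finite $2$-group, has open kernel.
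Indeed, the kernel of $E\to P$ is the last term of a chain $E=E_0\supset E_1\supset\dots$ in which each $E_{i+1}$ has index $2$ in $E_i$.
Since $E_i$ is free, $E_i\to\Z/2$ lifts to $\Z$.
So if $\psi^{-1}(E_i)$ is open, then so is $\psi^{-1}(E_{i+1})$.

Let $P$ be a finite $2$-group quotient of $Q$ in which $w_n\ne1$.
Let $P\x P$ act on the basis $(e_v)_{v\in P}$ of $\Z[P]$ by $(p,p')e_v=e_{pvp'^{-1}}$, and let $H=\Z[P]\rtimes(P\x P)$.
Define $h$ by $a_i\mapsto(s_i,1)$, $b_i\mapsto(1,s_i)$ and $c\mapsto e_1$.
Since $s_i^2=1$, the map $h^{-1}$ differs from $h$ only in that $c\mapsto-e_1$.
The diagonal of $P\x P$ fixes $e_1$, so Lemma \ref{wreath} applies.
We have $\omega_n(h^{\pm1})=\pm(e_1-e_{w_n})\ne0$, and therefore $\Psi_h(\theta_n)$ is nontrivial.

Lemma \ref{wreath} also applies to $E\x E$, where $E$ is free on the $s_i$, with $a_i$ and $b_i$ as before and $c\mapsto1$.
By naturality the composition $\Gamma\xrightarrow{\Psi_h}H^2\to P^4$ factors through $E^4$.
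So its kernel $V$ is open.
If $\theta_n\notin V$ we are done.
Otherwise some coordinate of $\Psi_h\colon V\to\Z[P]^2$ is a homomorphism $f\colon V\to\Z$ with $f(\theta_n)\ne0$, and $f^{-1}(2^j\Z)$ misses $\theta_n$ for large $j$.
\end{proof}

\begin{proof}[(c)]
In $\Z/2*\Z/2$ the words of even length commute, so each $\bar\rho$, $\rho\in\RR$, is already trivial there.
\end{proof}

\section{Twisted bands}\label{bands}

List the relators of $G$, each one twice, and let $2g$ be the length of the list.
Up to conjugation each of them has the form $[y,v]$, where $v=x^{-i}\bar\rho x^i$.

Take a $2$-component unlink with meridians $x$ and $y$.
For each relator $[y,v]$ in the list attach to the second component a band, compatible with the orientation, whose core reads the word $v$ in the complement of the unlink.
We choose the bands disjoint and attach them in $g$ interlaced pairs, so that the result is a $2$-component link $L_*=(K_1,K_2)$.
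Push the bands into $B^4$ and cap off the unlink by standard disks lying deeper still.
We get a smooth ribbon surface $\Sigma=\Sigma_1\sqcup\Sigma_2$ bounded by $L_*$, where $\Sigma_1$ is a disk and $\Sigma_2$ has genus $g$.
In particular, $\lk(L_*)=0$.

The exterior of $\Sigma$ consists of a $0$-handle, a $1$-handle for each disk and a $2$-handle for each band \cite[\S6.2]{GS}.
Hence $\pi_1(B^4\but\Sigma)=G$, and $\pi_1(S^3\but L_*)$ maps onto it.
This remains true after inserting full twists into the bands.

Let $Y_*$ be the $(\Z/m\x\Z/2)$-covering of $B^4$ branched along $\Sigma$, with orders $m$ along $\Sigma_1$ and $2$ along $\Sigma_2$.
Then $\pi_1(Y_*)=\Gamma$.

The following lemma is our counterpart of the splitting in (\ref{melikhov}).

\begin{lemma}\label{definite}
Let $X_0$ be a smooth $4$-manifold made of handles of index $\le2$, and let $X_\nu$ be obtained by raising the framing of each $2$-handle by $\nu$.
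If $\nu$ is large enough, then all finite coverings of $X_\nu$ have positive definite intersection forms.
\end{lemma}

\begin{proof}
All the $X_\nu$ deformation retract onto the same $2$-complex.
For a finite covering, $H_2(\tilde X_\nu)$ is the group of cellular $2$-cycles $z=\sum z_ie_i$.
The number $z\cdot z$ is the self-linking number of the corresponding combination of framed attaching circles, so
\[(z\cdot z)_{\tilde X_\nu}=\nu\sum z_i^2+(z\cdot z)_{\tilde X_0}.\]
A generic pushoff of the $2$-complex in $X_0$ meets it in some number $A$ of transverse intersection points of $2$-cells.
The lifts of such a point match the lifts of one cell bijectively with those of the other.
By the Cauchy--Schwarz inequality they contribute at most $\sum z_i^2$ to $|(z\cdot z)_{\tilde X_0}|$.
So any $\nu>A$ will do.
\end{proof}

Let $\sigma(L)$ and $\nul(L)$ be the signature and the nullity of $V+V^T$, where $V$ is the Seifert matrix of a connected Seifert surface for $L$.
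If $X$ is the double covering of $B^4$ branched along a smooth surface bounded by $L$, then $|\sigma(L)|=|\sigma(X)|$ and $\nul(L)=b_1(\partial X)$ \cite{KT}.

\begin{proposition}\label{twisting}
The bands can be twisted so that

(a) all finite coverings of $Y_*$ have positive definite intersection forms;

(b) $|\sigma(K_2)|=2g$;

(c) $|\sigma(L_*)|=2g$ and $\nul(L_*)=1$.
\end{proposition}

\begin{proof}
Let $X'$ and $X''$ be the double coverings of $B^4$ branched along $\Sigma_2$ and along $\Sigma$.
Each of $Y_*$, $X'$, $X''$ has the following standard handle decomposition (see \cite{AK}, \cite[\S6.3]{GS}).
The part lying over the inner ball, which contains only the disks, is a $1$-handlebody.
A small $3$-ball around a band meets the unlink in a trivial $2$-string tangle.
Since the branching order along $\Sigma_2$ is $2$, its preimage consists of solid tori, and a $2$-handle is attached along each of them.

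A full twist of the band in the appropriate direction keeps the attaching circles and raises their framings by $2$.
By Lemma \ref{definite}, sufficiently many twists in every band achieve (a) and make $X'$ and $X''$ positive definite.

The manifold $X'$ is a ball with $2g$ handles of index $2$, which gives (b).
The manifold $X''$ is $S^1\x B^3$ with $2g$ handles of index $2$, and $\pi_1(X'')=\Z$ by Proposition \ref{theta}(c).
So $b_2(X'')=2g$.
Since its form is nondegenerate, $b_1(\partial X'')=b_1(X'')=1$, which gives (c).
\end{proof}

From now on $L_*$, $\Sigma$ and $Y_*$ are fixed as in Proposition \ref{twisting}, and $M=\partial Y_*$.

\section{Whitehead surgery}\label{whitehead}

Let $T$ be a tubular neighborhood of an unknot $\eta\subset S^3$, and let $C\subset T$ be the untwisted Whitehead double of $\eta$, with framing $-1$.
In the universal covering of $T$, with deck transformation $t$, a lift $\tilde C$ links $t\tilde C$ and $t^{-1}\tilde C$ once, and links no other translate.
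We choose the clasp so that these two linking numbers are $-1$.
The Cochran pairing of $C$ with its framed pushoff $C'$ equals the framing at $t=1$, so
\[\langle C,C'\rangle=\sum_i\lk(\tilde C,t^i\tilde C')\,t^i=-(t-1+t^{-1}).\tag{2}\label{pairing}\]

By {\it Whitehead surgery along $\eta$} we mean the surgery on $C$.
It transforms $S^3$ into $S^3$, and hence a link in $S^3\but T$ into a new link.
It replaces $T$ by the exterior $E_J$ of a knot $J$ (a trefoil), so that the longitude and the meridian of $\eta$ become the meridian and the longitude of $J$.

\begin{lemma}\label{cft}
Let $F\subset B^4$ be a surface, and let $\eta\subset S^3\but\partial F$ be an unknot which is null-homotopic in $B^4\but F$.
Then the link obtained from $\partial F$ by Whitehead surgery along $\eta$ bounds a surface $F'\subset B^4$ homeomorphic to $F$.
Moreover, every loop in $S^3\but(\partial F\cup T)$ which is null-homotopic in $B^4\but F$ is null-homotopic in $B^4\but F'$.
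\end{lemma}

For slice disks the first assertion is a special case of the main theorem of \cite{CFT}.
We include a proof, since we need arbitrary surfaces and the second assertion.
It rests on Freedman's theorem that an untwisted Whitehead double of a boundary link, with any signs of the clasps, bounds disjoint locally flat disks in $B^4$ whose complement has free fundamental group \cite{F2} (see also \cite{FT}, \cite{CKP}).

\begin{proof}
The curve $\eta$ bounds a smooth generically immersed disk $\delta$ in the open set $B^4\but F$, with $p\ge1$ double points.
A regular neighborhood $N$ of $\delta$ is a kinky handle, with $\partial N=T\cup\partial_+N$.
It has the following standard description \cite[\S2]{F1}.
Let $U\subset S^3\but T$ be the unlink formed by untwisted Whitehead doubles of $p$ parallel meridians of $\eta$.
Then $N$ is the exterior of the standard disks bounded by $U$, and $\partial_+N$ is the $0$-surgery on $U$ in the solid torus $\overline{S^3\but T}$.
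This identification preserves the zero framing of $\eta$, since in both pictures it is the framing for which $\eta$ and its pushoff bound $2$-chains in $N$ with zero intersection number.

When $T$ is replaced by $E_J$, the link $U$ becomes an untwisted Whitehead double of $p$ untwisted parallel copies of $J$.
These copies form a boundary link.
Let $N'$ be the exterior of the disks given by Freedman's theorem.
Then $\partial N'=E_J\cup\partial_+N$ and $\chi(N')=1-p=\chi(N)$.
The group $\pi_1(N')$ is free and is normally generated by loops in $\partial_+N$.
Let
\[X=\overline{B^4\but N}\cup_{\partial_+N}N'.\]
Then $\partial X$ is the surgered $3$-sphere, $F\subset X$ and $\chi(X)=1$.

The image of $\pi_1(E_J)$ in $\pi_1(N')$ is a free group with cyclic abelianization, so it is cyclic.
Hence the longitude of $J$, which is a meridian of $\delta$, is null-homotopic in $N'$.
By transversality, a loop in $B^4\but(F\cup N)$ which is null-homotopic in $B^4\but F$ is a product of conjugates of this meridian and its inverse.
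So it is null-homotopic in $X\but F$.

For the same reason $\pi_1(B^4\but N)$ maps trivially to $\pi_1(X)$, and then so does $\pi_1(N')$.
Thus $X$ is simply connected with $\chi(X)=1$ and $\partial X=S^3$.
By \cite{F1} it is homeomorphic to $B^4$.
\end{proof}

\section{Signatures of coverings}\label{signatures}

We will use three known facts, all valid in the topological category.
\begin{enumerate}
\item[(S1)] If $L$ bounds a connected surface $F$ in $B^4$, then $|\sigma(L)|+\nul(L)\le b_1(F)$.
This is the Murasugi--Tristram inequality; see \cite{KT}, \cite{CNT}.
\item[(S2)] Let $\tilde X\to X$ be a regular covering of finite degree $d$ between closed $4$-manifolds.
Suppose that it is unbranched, or branched along a locally flat oriented surface all of whose components have zero self-intersection.
Then $\sigma(\tilde X)=d\,\sigma(X)$; see \cite{GKS}.
\item[(S3)] For each closed oriented $3$-manifold $M$ there is a constant $C_M$ such that $|\sigma(\tilde Y)-d\,\sigma(Y)|\le C_Md$ for every $4$-manifold $Y$ with $\partial Y=M$ and every regular covering $\tilde Y\to Y$ of finite degree $d$.
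This is the Cheeger--Gromov bound; see \cite{CG}, \cite{Cha2}.
\end{enumerate}

Call a homomorphism $\pi'\to\pi$ of finitely generated groups {\it dense} if its image is dense in $\widehat\pi$, or equivalently if it is onto on $H_1(\,\cdot\,;\Z/2)$.
Let $\pi_0\subset\pi$ be a normal subgroup whose index is a power of $2$.
Its closure in $\widehat\pi$ is open and equals $\widehat{\pi_0}$.
So a dense homomorphism maps onto $\pi/\pi_0$, and restricts to a dense homomorphism from the preimage of $\pi_0$ to $\pi_0$.

Let $b^-$ denote the number of negative eigenvalues of the intersection form.

\begin{lemma}\label{count}
Let $Y$ be a $4$-manifold with connected boundary $M$ such that $\pi_1(M)\to\pi_1(Y)$ is dense.
Let $(\tilde Y,\tilde M)$ be the covering corresponding to a finite $2$-group quotient of $\pi_1(Y)$.
Then $b_1(\tilde Y)\le b_1(\tilde M)$ and
\[2b^-(\tilde Y)=\chi(\tilde Y)-\sigma(\tilde Y)-1+2b_1(\tilde Y)-b_1(\tilde M).\]
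\end{lemma}

\begin{proof}
By the above, $\tilde M$ is connected and $\pi_1(\tilde M)\to\pi_1(\tilde Y)$ is dense.
So $H_1(\tilde Y,\tilde M)$ vanishes with coefficients in $\Z/2$, and hence in $\Q$.
Therefore $b_3(\tilde Y)=0$ and $b_2(\tilde Y)=\chi(\tilde Y)-1+b_1(\tilde Y)$.
By the exact sequence of the pair, the nullity of the intersection form is $b_1(\tilde M)-b_1(\tilde Y)$.
It remains to note that $2b^-$ is the rank of the form minus its signature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Let $V\subset\pi_1(Y_*)$ be an open subgroup and $f\colon V\to\Z$ a homomorphism.
Passing to a smaller open subgroup, we may assume that $V$ is the kernel of the surjection $\pi_1(Y_*)\to P$, where $P$ is a finite $2$-group quotient of $\pi_1(Y)$.

The $P$-coverings $\tilde Y$ and $\tilde Y_*$ agree over $M$.
By (S2), applied to $Y\cup_M(-Y_*)$, they have the same $\chi-\sigma$.
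Subtracting the formulas of Lemma \ref{count} for $\tilde Y$ and $\tilde Y_*$, we get
\[b_1(\tilde Y)-b_1(\tilde Y_*)=b^-(\tilde Y)-b^-(\tilde Y_*)=b^-(\tilde Y)\ge0.\]

The group $V=\pi_1(\tilde Y_*)$ has dense image in $\widehat{\pi_1(\tilde Y)}$.
Writing $\Z_2$ for the $2$-adic integers, we obtain an injection
\[\Hom\big(\pi_1(\tilde Y),\Z_2\big)=\Hom_{\rm cont}\big(\widehat{\pi_1(\tilde Y)},\Z_2\big)\longrightarrow\Hom(V,\Z_2),\]
whose image consists of continuous homomorphisms.
These are free $\Z_2$-modules of ranks $b_1(\tilde Y)\ge b_1(\tilde Y_*)$, so the image has finite index.
Thus $2^if$ is $2$-adically continuous for some $i$, and hence so is $f$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The kernel of $\pi_1(S^3\but L_*)\to G$ is normally generated by finitely many elements $\kappa_1,\dots,\kappa_s$, since $G$ is finitely presented.
We fix loops representing them, and two loops representing lifts of $x$ and $y$.
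The word $\theta_n$ then determines a loop in $S^3\but L_*$.
Let $\pi_1(M)$ be generated by $r$ elements, and fix a positive integer
\[N>\chi(Y_*)-\sigma(Y_*)+C_M+r.\tag{3}\label{choice}\]
None of these choices depends on $n$.

Given $n$, add to a diagram of $L_*$ a collection of $k=N(s+1)$ disjoint knots $\eta_1,\dots,\eta_k$, with $N$ of them freely homotopic to each of $\kappa_1,\dots,\kappa_s,\theta_n$.
Change crossings among the $\eta_j$ so that they form an unlink in $S^3$; this does not affect their homotopy classes in $S^3\but L_*$.
Let $L_n$ be the result of Whitehead surgeries along all the $\eta_j$.
The surgery curves form a $(-1)$-framed unlink, so a diagram of $L_n$ can be found algorithmically.

\begin{lemma}\label{lower}
(a) $\lk(L_n)=0$, and every surface bounded by the second component of $L_n$ has genus at least $g$.

(b) Every connected surface bounded by $L_n$ has Euler characteristic at most $-2g$.
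\end{lemma}

\begin{proof}
Each $\eta_j$ has zero linking numbers with $K_1$ and $K_2$.
So $K_2$ and $L_*$ have Seifert surfaces missing the tubular neighborhoods of the $\eta_j$.
Whitehead surgeries do not change linking numbers of curves outside these neighborhoods.
Hence they preserve $\lk(L_*)$, $\sigma(K_2)$, $\sigma(L_*)$ and $\nul(L_*)$.
Now apply Proposition \ref{twisting}(b,c) and (S1).
\end{proof}

Consequently $g_4(L_n)\ge g$ and $\chi_4(L_n)\le2-2g$.
Each of these is an equality if and only if
\[\text{$L_n$ bounds a surface $F_1\sqcup F_2$, where $F_1$ is a disk and $F_2$ has genus $g$.}\tag{$**$}\label{bounds}\]

\begin{proof}[Proof of Theorem \ref{main}. (a)]
If $n\in\A$, then by Proposition \ref{theta}(a) all the $\eta_j$ are null-homotopic in $B^4\but\Sigma$.
We apply Lemma \ref{cft} to them one at a time.
After each step the remaining curves still form an unlink with the same zero framings, and are null-homotopic in the complement of the new surface.
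This proves (\ref{bounds}).
\end{proof}

\begin{proof}[(b)]
Let $n\in\B$, and suppose that (\ref{bounds}) holds.

{\it A second $4$-manifold bounded by $M$.}
Let $W$ be the trace of the Whitehead surgeries, that is, $S^3\x[0,1]$ with $k$ handles of index $2$ attached to $S^3\x\{1\}$.
The core of the $j$th handle, together with a null-homotopy of its attaching circle in the neighborhood of $\eta_j$, forms an immersed sphere.
These $k$ spheres are disjoint from each other and from $L_*\x[0,1]$.

Glue $-W$ to the ball containing $F_1\sqcup F_2$.
We get a simply connected $4$-manifold $Z$ with $\partial Z=S^3$, in which $L_*$ bounds a surface $F$ homeomorphic to $\Sigma$ component by component.
The spheres form a basis of $H_2(Z)$ in which the intersection form is the identity matrix.
So $\chi(Z)=k+1$ and $\sigma(Z)=k$.
The components of $F$ are null-homologous in $(Z,\partial Z)$, so $H_1(Z\but F)\simeq\Z^2$ is generated by the meridians.

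Let $Y$ be the $(\Z/m\x\Z/2)$-covering of $Z$ branched along $F$.
Then $\partial Y=M$ and $\chi(Y)-\chi(Y_*)=2mk$.
By (S2), applied to the branched covering $Y\cup(-Y_*)\to Z\cup(-B^4)$, also $\sigma(Y)-\sigma(Y_*)=2mk$.
Thus
\[\chi(Y)-\sigma(Y)=\chi(Y_*)-\sigma(Y_*).\tag{4}\label{balance}\]
Divide $\pi_1(S^3\but L_*)$ and $\pi_1(Z\but F)$ by the $m$th power of the first meridian and the square of the second.
The homomorphism between the quotients is an isomorphism on $H_1\simeq\Z/m\x\Z/2$, so it is dense.
Hence so is its restriction $\pi_1(M)\to\pi_1(Y)$ to the commutator subgroups.

{\it The lifts of the $\eta_j$ die in $\widehat{\pi_1(Y)}$.}
Each $\eta_j$ lifts homeomorphically to $M$.
Let $\tilde Y$ correspond to a finite $2$-group quotient $P$ of $\pi_1(Y)$, and suppose that some lift of some $\eta_j$ maps to $\gamma\ne1$ in $P$.
Then the same is true, up to conjugacy, of lifts of $N$ of the curves $\eta_j$.

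Each of these $N$ lifts has its sphere in $Y$, and this sphere has $|P|$ lifts in $\tilde Y$.
By (\ref{pairing}), and since $W$ was reversed, their intersection matrix is that of multiplication by $\gamma-1+\gamma^{-1}$ on $\R[P]$.
If $d\ge2$ is the order of $\gamma$, its eigenvalues are $2\operatorname{Re}\zeta-1$, where $\zeta$ runs $|P|/d$ times over the $d$th roots of unity.
At least half of them are negative.
The $N$ spheres are disjoint, so $2b^-(\tilde Y)\ge N|P|$.

On the other hand, $b_1(\tilde M)\le r|P|$.
So Lemma \ref{count}, (S3) and (\ref{balance}) give
\[2b^-(\tilde Y)\le\chi(\tilde Y)-\sigma(\tilde Y)+b_1(\tilde M)\le\big(\chi(Y_*)-\sigma(Y_*)+C_M+r\big)|P|,\]
which contradicts (\ref{choice}).

{\it Conclusion.}
The map $\pi_1(M)\to\pi_1(Y_*)=\Gamma$ is onto, and its kernel is normally generated by the lifts of $\kappa_1,\dots,\kappa_s$.
By the previous step $\pi_1(M)\to\widehat{\pi_1(Y)}$ factors through $\Gamma$, and the resulting map $\Gamma\to\widehat{\pi_1(Y)}$ kills $\theta_n$.
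So in the induced topology on $\Gamma$ every open subgroup contains $\theta_n$.
But this topology is saturated, by (\ref{balance}), Proposition \ref{twisting}(a) and Theorem \ref{rigidity}.
This contradicts Proposition \ref{theta}(b).
\end{proof}

\end{document}
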